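# A comparison principle for KdV and the sharp time of validity of the KdV approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Waves of amplitude $\epsilon^2$ and length $\epsilon^{-1}$ in the Boussinesq equation and in the Fermi–Pasta–Ulam–Tsingou (FPUT) lattice are described by two KdV equations. For general data this was known up to times $\epsilon^{-3}\log(1/\epsilon)$ at best. We prove it for all times $o(\epsilon^{-5})$, for arbitrary smooth localized profiles. We identify the leading error and show that the approximation fails at times of order $\epsilon^{-5}$ whenever a profile is not reflectionless. The main tool is an exact formula showing that the integrated Green's function of KdV, linearized about any Schwartz solution, is nonnegative. It yields a comparison principle for KdV and a stability estimate that grows only linearly in time.

## 1. Results

Consider
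$$r_t=\Lambda p,\qquad p_t=\Lambda f(r),\qquad \Lambda=i\omega(-i\partial_x),\tag{1.1}$$
where $f(r)=r+r^2+\beta r^3+O(r^4)$ is smooth, in two cases.

- **(B)** $x\in\mathbb R$ and $\omega(k)=k/\sqrt{1+k^2}$. For $f=r+r^2$ this is the Boussinesq equation $r_{tt}-r_{xx}=(r^2)_{xx}+r_{ttxx}$ studied by Wayne and Wright [WW].
- **(F)** $r$ lives on $\mathbb Z$, $p$ lives on $\mathbb Z+\frac12$, and $\omega(k)=2\sin(k/2)$, so that $\Lambda g(x)=g(x+\frac12)-g(x-\frac12)$. This is the FPUT lattice.

Write $\omega=k-\gamma k^3+\gamma'k^5+O(k^7)$. Thus $(\gamma,\gamma')=(\frac12,\frac38)$ in (B) and $(\frac1{24},\frac1{1920})$ in (F). The KdV vector field and the next member of its hierarchy are
$$K_3(U)=-\gamma U'''-UU',\qquad K_5(U)=-\gamma'\Big(U^{(5)}+\tfrac5{3\gamma}UU'''+\tfrac{10}{3\gamma}U'U''+\tfrac5{6\gamma^2}U^2U'\Big).$$
As in [WW], we take data
$$(r,p)(x,0)=\epsilon^2(U_0+V_0,\;V_0-U_0)(\epsilon x).\tag{1.2}$$
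Let $U,V$ solve $U_T=K_3(U)$ and $V_T=-K_3(V)$ with data $U_0,V_0$. The relative error of a pair of profiles is
$$\operatorname{err}[U,V](t)=\epsilon^{-3/2}\big\|(r,p)(t)-\epsilon^2(U+V,\;V-U)\big\|_2 .$$
Here $U$ is evaluated at $(\epsilon(x-t),\epsilon^3t)$ and $V$ at $(\epsilon(x+t),\epsilon^3t)$, and the norm is that of $L^2$ or $\ell^2$. In this normalization the solution itself has size of order one.

### Previous results

The approximation was justified for $t\lesssim\epsilon^{-3}$ by Schneider [Sc] for (B), by Schneider and Wayne [SW] for (F), and by Bambusi and Ponno [BP] for periodic chains. Wayne and Wright [WW] constructed corrections with relative error $O(\epsilon^4)$ on the same time scale.

Higher order normal forms based on Kodama's transformation [Ko] were derived in [B, GPR]. The survey [BCM, §4.2] names it as a major limitation of this theory that validity is still restricted to the KdV time scale, where the higher order terms have no macroscopic effect.

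The longest times known to me for general data are $c\epsilon^{-3}\log(1/\epsilon)$. These are due to Khan and Pelinovsky [KP] and, at low regularity, to Koch and Liu [KL] and Hong and Jang [HJ1]. See [HJ2] for the good Boussinesq equation. Results for all time are known near solitary waves and their superpositions [FP, HW, M].

### New results

**Theorem 1.** For each $\theta\in(0,1)$ there is $N$ with the following property. Let $U_0,V_0$ be real Schwartz functions with $\|\langle X\rangle^N(U_0,V_0)\|_{H^N}\le A$, where $A$ is arbitrary. There are $c,C,\epsilon_0>0$, depending only on $\theta$, $A$ and the model, such that for $\epsilon<\epsilon_0$ the solution of (1.1)–(1.2) exists for $0\le t\le c\epsilon^{-5}$. On this interval, with $\mu=\epsilon^2+\epsilon^5t$, the following hold.

**(a) Validity.** $\operatorname{err}[U,V](t)\le C\mu^\theta$.

**(b) The leading correction.** There are solutions $U^\epsilon,V^\epsilon$ of the same two KdV equations, with data $U_0+O(\epsilon^2)$ and $V_0+O(\epsilon^2)$ constructed in §4, such that
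$$\operatorname{err}\big[U^\epsilon+\epsilon^5tK_5(U^\epsilon),\;V^\epsilon-\epsilon^5tK_5(V^\epsilon)\big](t)\le C(\mu^2+\epsilon\mu^{1/2})^\theta .$$

**(c) Sharpness.** Suppose the reflection coefficient of $-\partial^2-U_0/(6\gamma)$, or that of $-\partial^2-V_0/(6\gamma)$, is not identically zero. Then there are $c_1,\mu_1>0$, depending on the data, such that
$$\liminf_{\epsilon\to0}\operatorname{err}[U,V](t_\epsilon)\ge c_1\mu_0\qquad\text{whenever }\epsilon^5t_\epsilon\to\mu_0\in(0,\mu_1].$$

For data as in (c) and times $t_\epsilon\le\mu_1\epsilon^{-5}$, the KdV error therefore tends to zero **if and only if** $t_\epsilon=o(\epsilon^{-5})$. In §7 we prove the analogue of (a) for periodic data, including the finite FPUT chain.

The logarithmic barrier comes from the factor $e^{CT}$ in Gronwall estimates for the linearized KdV equation. The next theorem removes it. Put $Jw(x)=\int_x^\infty w$.

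**Theorem 2.** Let $q$ be a real Schwartz solution of $q_t=-q'''+6qq'$. Let $G(x,t;y,s)$, $t>s$, be the real fundamental solution of the Lax evolution
$$\psi_t=B\psi,\qquad B=-4\partial^3+6q\partial+3q'.$$
For $T>0$, every Schwartz solution of $w_t=-w'''+6(qw)'$ satisfies $Jw(x,T)=\int\mathcal K(x,y)w(y,0)\,dy$, where
$$\boxed{\ \mathcal K(x,y)=48\int_0^T\!\!\int_{\mathbb R}G(x,T;z,t)^2\,G(z,t;y,0)^2\,dz\,dt\ \ge0.\ }\tag{1.3}$$
If $|q|\le M$ on $\mathbb R\times[0,T]$ and $0<\alpha\le(1+T)^{-1}$, then
$$\sup_x\int\mathcal K e^{\alpha(x-y)}dy+\sup_y\int\mathcal K e^{\alpha(x-y)}dx\le C(M)\,\alpha^{-1}.\tag{1.4}$$

Integrating along the segment between two initial data gives the following.

**Corollary (comparison principle).** If two Schwartz solutions of KdV satisfy $q_1\le q_2$ at time $0$, then $\int_x^\infty q_1(y,t)\,dy\le\int_x^\infty q_2(y,t)\,dy$ for all $x$ and all $t\ge0$.

Theorem 2 does not refer to (1.1), so it can serve for other long wave limits. The a priori bounds of §3 do depend on the model, and I do not prove them for the full water wave problem.

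We use these standard facts: the KdV flow is smooth on Schwartz space; its polynomial conservation laws [KMGZ] bound each $H^j$ norm uniformly in time; and $K_5(U)$ solves the equation linearized about a solution $U$.

## 2. Proof of Theorem 2

Notation in this section is independent of the later ones. Let $L=-\partial^2+q$, and let $L^2_a$ be the space with norm $\|e^{ax}\cdot\|_2$, $a>0$. We embed the linearized equation in the family
$$F_t=-F'''+6qF'-3\nu^2JF,\qquad\nu\in\mathbb R.\tag{2.1}$$
This is the linearized potential KP-II equation at transverse frequency $\nu$.

On $e^{-\eta x}$ with $\operatorname{Re}\eta=a$, the operators $J$ and $-\partial^3$ act as $1/\eta$ and $\eta^3$, and $\operatorname{Re}\eta^3=a^3-3a(\operatorname{Im}\eta)^2$. So (2.1) and $\psi_t=B\psi$ are parabolic in $L^2_a$, as in Kato [Ka]. Their constant coefficient semigroups are convolutions independent of $a$, and gain a derivative at cost $t^{-1/2}$. The Duhamel series therefore give unique propagators, consistent for different $a$.

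Let $R_\nu(t,s)w$ be the solution of (2.1) with $F(s)=Jw$. If $w$ solves the linearized KdV equation with $w(0)\in C_c^\infty$, then $Jw(T)=R_0(T,0)w(0)$.

### Step 1. A convolution square root of $R_0$

In this step norms are those of $L^2_a$, and constants may depend on $a,q,T$. Integration by parts gives
$$\tfrac d{dt}\|F\|^2\le-6a\|F'\|^2-6a\nu^2\|JF\|^2+C\|F\|^2 .$$
The same inequality holds for $F'$. Hence $F=R_\nu w$ with $\|w\|=1$ satisfies $\|F'\|\le C$.

By Plancherel, $y=\|F\|^2\le\|F'\|\|JF\|$. Thus $y'\le Cy-c\nu^2y^2$, and also $y'\le(C-c|\nu|)y$. Using the first inequality on the first half of $[s,t]$ and the second on the second half gives
$$\|R_\nu(t,s)\|\le C\big(1+|\nu|\sqrt{t-s}\big)^{-1}e^{-c|\nu|(t-s)}.$$
In particular $\int\|R_\nu(t,s)\|\,d\nu\le C(t-s)^{-3/4}$, which justifies the uses of Fubini below. Put $\bar R=\int_{\mathbb R}R_\nu\,d\nu$.

Duhamel's formula gives
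$$\int_0^TR_\nu(T,t)R_{\nu'}(t,0)\,dt=\frac{R_\nu(T,0)-R_{\nu'}(T,0)}{3(\nu'^2-\nu^2)}.$$
Integrate over $(\nu,\nu')\in\mathbb R^2$. By symmetry the right side gives eight times its integral over $0<\nu<\nu'$. Substitute $\nu=\rho\nu'$ and use Frullani's integral:
$$\int_0^T\bar R(T,t)\bar R(t,0)\,dt=\frac83\int_0^1\frac{\log(1/\rho)}{1-\rho^2}\,d\rho\;R_0(T,0)=\frac{\pi^2}3R_0(T,0).\tag{2.2}$$
This is a form of Balakrishnan's formula for a square root [Ba].

### Step 2. The kernel of $\bar R$ is $4\pi G^2$

Let $\psi_\pm=e^{\mp(\kappa x-4\kappa^3t)}m_\pm$ be the Jost solutions of $L\psi=-\kappa^2\psi$, $\psi_t=B\psi$. Fix $\kappa_0$ large. For $\operatorname{Re}\kappa\ge\kappa_0$, uniformly in $x$ and in bounded $t$, the $m_\pm$ are analytic in $\kappa$, equal $1+O(1/|\kappa|)$, and have bounded $x$-derivatives. The Wronskian is $\mathrm{Wr}=2\kappa(1+O(1/|\kappa|))$ and is independent of $t$. See [DT, GT]. Define
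$$g(\kappa)=\frac{\psi_+(x,t)\psi_-(y,s)}{\mathrm{Wr}}=\frac{e^{-\kappa(x-y)+4\kappa^3(t-s)}}{2\kappa}\big(1+O(1/|\kappa|)\big).$$

We need two facts at $t=s$. There, let $g^*$ denote $g$ with $x$ and $y$ exchanged.

- For $x\ge y$, $g$ is the kernel of $(L+\kappa^2)^{-1}$.
- $E=g-g^*$ solves $LE=-\kappa^2E$ with $E=0$ and $E_x=-1$ at $x=y$. So $E$ is entire in $\kappa^2$, and is $O(1/|\kappa|)$ for fixed $x,y$ and bounded $\operatorname{Re}\kappa$.

For $t>s$ and $b\ge\kappa_0^2$ set
$$G=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=b}g(\sqrt\zeta)\,d\zeta,\qquad H_\nu=\frac1{\pi i}\int_{\operatorname{Re}\zeta=b}g(\sqrt\zeta)\,g(\sqrt{\zeta-i\nu})\,d\zeta .\tag{2.3}$$
On these lines $g$ decays like $e^{-c|\zeta|^{3/2}}$, locally uniformly in $x,y$. So the integrals converge absolutely and do not depend on $b$. Conjugation shows that $G$ is real, and Fubini gives
$$\int_{\mathbb R}H_\nu\,d\nu=4\pi G^2.\tag{2.4}$$
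We now identify these two kernels.

*$G$ is the fundamental solution of $\psi_t=B\psi$.* Deform the contour to $\operatorname{Re}\kappa=a\ge\kappa_0$, where $\zeta=\kappa^2$. For $\varphi\in C_c^\infty$ and $a'>a$,
$$\int G\varphi\,dy=\int\Big(\frac1{2\pi i}\int_{\operatorname{Re}\kappa=a}\frac{2\kappa g(\kappa)}{a'^2-\kappa^2}\,d\kappa\Big)(L(s)+a'^2)\varphi\,dy .$$
This function solves the equation and is continuous up to $t=s$. It is $O(e^{-ax})$ for every large $a$, so it lies in $L^2_a$ for large $a$.

Evaluate the bracket at $t=s$. For $x\ge y$, closing the contour to the right gives $g(a')$. For $x<y$, write $g=g^*+E$. The term $g^*$ gives $g^*(a')$. The term $E$ gives zero, because its integrand is odd in $\kappa$ and the contour can be moved to the imaginary axis. So the bracket is the kernel of $(L+a'^2)^{-1}$, and the initial value is $\varphi$.

*$H_\nu$ is the kernel of $R_\nu$.* For $\nu=0$ this is a version of Sachs's squared eigenfunction formula [Sa]. Let $\psi_j=\psi_+(\cdot\,;\kappa_j)$ and $F=\psi_1\psi_2$. The Lax equations give
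$$F_t+F'''-6qF'=3(\kappa_2^2-\kappa_1^2)(\psi_1'\psi_2-\psi_1\psi_2')=3(\kappa_1^2-\kappa_2^2)^2JF .$$
So $F$ solves (2.1) when $\kappa_1^2=\zeta$ and $\kappa_2^2=\zeta-i\nu$.

Use $\eta=\kappa_1+\kappa_2$ as the integration variable. Then $\kappa_{1,2}=\frac12(\eta\pm i\nu/\eta)$ and $d\zeta=2\kappa_1\kappa_2\,d\eta/\eta$. The contour is asymptotic to $\arg\eta=\pm\pi/4$, and can be deformed to $\operatorname{Re}\eta=a$ for any $a$ that is large in terms of $\nu$. With $g_j=g(\kappa_j)$,
$$H_\nu=\frac1{2\pi i}\int4\kappa_1\kappa_2\,g_1g_2\frac{d\eta}\eta=\frac1{2\pi i}\int_{\operatorname{Re}\eta=a}e^{-\eta(x-y)+(\eta^3-3\nu^2/\eta)(t-s)}\big(1+O(1/|\eta|)\big)\frac{d\eta}\eta .$$
Hence, for $w\in C_c^\infty$, the function $\int H_\nu w\,dy$ solves (2.1) in $L^2_a$ for large $a$. It has a limit in $L^2_a$ as $t\downarrow s$: the main term is the constant coefficient solution, and dominated convergence applies to the remainder.

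The limiting kernel is the principal value integral at $t=s$. For $x>y$ it vanishes, by closing the contour to the right. For $x<y$ use
$$g_1g_2=E_1E_2-g_1^*g_2^*+g_1g_2^*+g_1^*g_2 .$$

- The term $E_1E_2$ is entire in $\zeta$. Truncate the $\zeta$-contour at $|\zeta|\sim R$ and close it by a segment of length $O(R^{1/2})$, on which $E_1E_2=O(1/R)$. This term contributes $0$.
- The term $g_1^*g_2^*$ contributes $0$, by closing to the right.
- Since $\kappa_1-\kappa_2=i\nu/\eta$, each of the last two terms, multiplied by $4\kappa_1\kappa_2$, is $1+O(1/|\eta|)$ in $\operatorname{Re}\eta\ge a$. Each contributes $\frac12$.

The limiting kernel is therefore $\mathbf 1_{x<y}$, the kernel of $J$. By uniqueness, $H_\nu$ is the kernel of $R_\nu$.

Now (2.2) and (2.4) give (1.3) for $w(0)\in C_c^\infty$, since $3(4\pi)^2/\pi^2=48$.

### Step 3. The uniform bound

Norms are now those of $L^2_\alpha$ with $0<\alpha\le1$, and constants depend only on $M$. Let $\psi_t=B\psi$ with $\psi(s)=\varphi\in C_c^\infty$ real, and let $\sigma=\alpha(t-s)\le1$. From
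$$\partial_t\psi^2=\partial_x\big(-4(\psi^2)''+12\psi'^2+6q\psi^2\big)$$
we get
$$\tfrac d{d\sigma}\|\psi\|^2\le-24\|\psi'\|^2+C\|\psi\|^2.\tag{2.5}$$
Thus $\|\psi\|^2$ and $\int\|\psi'\|^2d\sigma$ are at most $C\|\varphi\|^2$.

The function $\phi=L\psi$ solves the same equation, so it also satisfies (2.5). Integrating by parts in $\|\phi\|^2=\langle\phi,-\psi''+q\psi\rangle$ gives
$$\|\phi\|^2\le2\|\phi'\|\|\psi'\|+C(\|\psi'\|^2+\|\psi\|^2).$$
Consequently
$$\tfrac d{d\sigma}\big(\sigma^2\|\phi\|^2\big)\le C\sigma\|\phi\|^2-24\sigma^2\|\phi'\|^2\le C(\|\psi'\|^2+\|\psi\|^2).$$
Hence $\|e^{\alpha x}\psi\|_{H^2}\le C\sigma^{-1}\|\varphi\|$. The inequality $\|h\|_\infty^2\le C\|h\|_2^{3/2}\|h\|_{H^2}^{1/2}$ now gives $\|e^{\alpha x}\psi\|_\infty^2\le C\sigma^{-1/2}\|\varphi\|^2$. By duality,
$$\int G(x,t;y,s)^2e^{2\alpha(x-y)}\,dy\le C\big(\alpha(t-s)\big)^{-1/2}.$$

By (2.3), the kernel associated with the solution $q(-x,-t)$ is $G(-y,-s;-x,-t)$. So the same bound holds for the integral in $x$. Insert these bounds in (1.3), use $\int_0^T(t(T-t))^{-1/2}dt=\pi$, and replace $2\alpha$ by $\alpha$. This proves (1.4).

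Finally, (1.4) gives $\int_{y<x+R}\mathcal K\,dy\le CR$ for $R\ge1+T$. So the representation extends from $C_c^\infty$ to Schwartz data by density. ∎

## 3. A priori bounds up to time $\epsilon^{-5}$

Let $\hat g(k)=\frac1{2\pi}\int ge^{-ikx}dx$. In case (F), integrals in $x$ are sums, $k\in\mathbb R/2\pi\mathbb Z$, and $|k|$ is the distance to $0$. The norm
$$\|g\|_{s,\epsilon}^2=\epsilon\int\langle k/\epsilon\rangle^{2s}|\hat g|^2dk$$
is the $H^s$ norm in the variable $X=\epsilon x$. For integers $s\ge1$ the usual product and composition estimates hold uniformly in $\epsilon$. Since $\Lambda$ is bounded, also on polynomially weighted spaces, (1.1) is an ODE in these spaces. Solutions exist and remain Schwartz as long as this norm stays bounded.

**Proposition 3.** Let $s\ge2$ and $N\ge s+4$. There is $c>0$ such that, for small $\epsilon$, $\|(r,p)(t)\|_{s,\epsilon}\le C\epsilon^2$ for $0\le t\le c\epsilon^{-5}$.

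*Proof.* We correct the $s$-th KdV integral by multilinear terms, in the manner of [CKSTT].

**Diagonal variables.** Let $\mathcal C$ be the dispersion curve, with wave number $k$ and frequency $\varpi$.

- In (B), $\mathcal C=\{(\sigma,k):\sigma=\pm1\}$, $\varpi=\sigma\omega(k)$, and $z=\frac12(\hat r-\sigma\hat p)$.
- In (F), $\mathcal C=\{\vartheta\in\mathbb R/2\pi\mathbb Z\}$, $k=2\vartheta$, $\varpi=2\sin\vartheta$, and $z=\frac12(\hat r-\hat p)(2\vartheta)$. Here $\hat p$ is $2\pi$-antiperiodic.

In both cases two points of $\mathcal C$, with opposite $\varpi$, lie over each $k$, and $\hat r(k)$ is the sum of the two values of $z$. Near $k=0$ the sheets carry signs $\sigma$, with $\varpi=\sigma\omega(k)$. The involution $\zeta\mapsto-\zeta$ of $\mathcal C$ reverses $k$ and $\varpi$ and fixes both points over $k=0$. The equation becomes
$$z_t=-i\varpi\big(z+\tfrac12\widehat{(f(r)-r)}\big).$$

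For a symmetric function $m$ on $\{\sum k_j=0\}\subset\mathcal C^n$, put $[m]=\int m\prod z(\zeta_j)$. Then
$$\tfrac d{dt}[m]=-i\big[m\textstyle\sum\varpi_j\big]-i[\mathsf N_2m]-i\beta[\mathsf N_3m]+(\text{terms from the }O(r^4)\text{ part of }f).$$
Here $\mathsf N_lm$ is the symmetrization of $\frac n2\sum_\zeta\varpi(\zeta)\,m(\zeta_1,\dots,\zeta_{n-1},\zeta)$, with $\zeta$ running over the two points above $k_n+\dots+k_{n+l-1}$.

Let $\mathcal N=\epsilon^{-2}\|z\|_{s,\epsilon}$. In estimates, order the frequencies as $k_*=|k_1|\ge|k_2|\ge\cdots$, so that $|k_2|\simeq k_*$. Placing the first two factors in $L^2$ and the others in $L^1$ gives
$$|m|\lesssim k_*^d|k_3|^e,\quad0\le d\le2s,\quad e\in\{0,1\}\quad\Longrightarrow\quad|[m]|\lesssim\epsilon^{2n+d+e-1}\mathcal N^n.\tag{3.1}$$

The $s$-th KdV integral has real symmetric homogeneous polynomial symbols $P_n$ of degree $2s+4-2n$, for $2\le n\le s+2$, with $P_2=k^{2s}$. Put $P_{s+3}=0$.

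**Quadratic and cubic terms.** Let $M=k^{2s}$ in (B) and $M=\varpi^{2s}$ in (F). Put $m_2=M$ where $\zeta_2=-\zeta_1$, and $m_2=0$ elsewhere. Then $\mathsf N_2m_2=-\frac13\sum\varpi_jM_j$. We cancel this term exactly with
$$m_3=\frac{\sum\varpi_jM_j}{3\sum\varpi_j}.$$
This symbol is smooth, and $|m_3|+|\nabla m_3|\lesssim\langle k_*\rangle^{2s}$, as we now check.

Near $k=0$ with equal signs, $\sum\varpi_j=-3\gamma\sigma k_1k_2k_3(1+O(k_*^2))$, and the numerator vanishes when any $k_j=0$. So $m_3$ is analytic there and equals $P_3+O(k_*^{2s})$.

Near $k=0$ with mixed signs, let $j$ be the index of the exceptional sign. Then $\sum\varpi_i=2\sigma_jk_j(1+O(k_*^2))$, and the numerator vanishes when $k_j=0$. So $m_3$ is analytic there and is $O(k_*^{2s})$.

In (F), the component $\sum\vartheta_j=0$ has $\sum\varpi_j=-8\prod\sin(\vartheta_j/2)$, and the numerator vanishes with each factor. The other component is its translate by $(\pi,\pi,\pi)$. So $m_3$ is analytic on a compact set.

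In (B) with $k_*\gtrsim1$, use that $\omega$ is increasing and strictly concave on $k>0$. This gives $|\sum\varpi_j|\gtrsim1$ unless $k_3$ is small and $\sigma_1=\sigma_2$. In that case numerator and denominator both vanish at $k_3=0$, and
$$k_3^{-1}\textstyle\sum\varpi_j=\sigma_3-\sigma_1\omega'(k_1)+O(k_3)$$
is bounded away from zero. Dividing both by $k_3$ gives the bounds.

**Higher terms.** Let $4\le n\le s+3$. Near $k=0$, let $\mathsf L_n$ be the polynomial obtained from $\mathsf N_2m_{n-1}$ by replacing $\varpi$ with $\sigma k$, and replacing $m_{n-1}$ with $P_{n-1}$ for equal signs and with $0$ for mixed signs. It has degree $2s+7-2n$. When all signs equal $\sigma$, conservation of the KdV integral says exactly that
$$\mathsf L_n=\sigma\gamma P_n\textstyle\sum k_j^3 .$$

For mixed signs, $\mathsf L_n$ is divisible by $\sum\sigma_jk_j$. To see this, note that $\mathsf L_n$ is a multiple of
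$$\sum_{\sigma=\pm1}\ \sum_{\{i,j\}}\sigma(k_i+k_j)P_{n-1}(k_i+k_j,\text{ the other frequencies}),$$
where the inner sum is over pairs whose complement has all signs equal to $\sigma$. If $\sum\sigma_jk_j=0$, the frequencies of each sign sum to zero. Fix $\sigma$. If exactly two indices have sign $-\sigma$, they form the pair, and $k_i+k_j=0$. If only $j$ has sign $-\sigma$, then $k_j=0$ and the inner sum is $\sigma P_{n-1}\sum_{i\ne j}k_i=0$. Otherwise the inner sum is empty.

Let $\chi$ be a smooth, even, symmetric cutoff to a small neighborhood of $k=0$. Define
$$m_n=\chi P_n\quad\text{(equal signs)},\qquad m_n=-\chi\,\mathsf L_n\big/\textstyle\sum\sigma_jk_j\quad\text{(mixed signs)},$$
and $m_n=0$ for $n>s+3$. The symbols remaining in $\frac d{dt}\sum[m_n]$ are
$$\mathsf R_n=m_n\textstyle\sum\varpi_j+\mathsf N_2m_{n-1}+\beta\mathsf N_3m_{n-2},\qquad4\le n\le s+5 .$$
Their terms of degree $2s+7-2n$ cancel by construction. So $\mathsf R_n=O(k_*^{(2s+9-2n)_+})$ for $k_*\le1$. Since $\varpi$ is bounded, $\mathsf R_n=O(k_*^{2s})$ for $k_*\ge1$. For $n\ge5$, (3.1) gives $|[\mathsf R_n]|\le C(\mathcal N)\epsilon^{2s+8}$.

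**The quartic term.** For $n=4$ the exponent $2s+1$ is one too high for (3.1). However, $\mathsf R_4$ is smooth, symmetric, and odd under the involution, with
$$|\mathsf R_4|\lesssim k_*^{2s}\min(k_*,1),\qquad|\nabla\mathsf R_4|\lesssim k_*^{2s}.$$
Fix a small $c_0>0$. Where $|k_3|\ge c_0\min(k_*,1)$, we have $|\mathsf R_4|\lesssim k_*^{2s}|k_3|$. Elsewhere, move $k_3,k_4$ to $0$ with $\zeta_1$ fixed. Then $\zeta_2$ moves to one of the two points over $-k_1$.

- If that point is $-\zeta_1$, then $\mathsf R_4$ vanishes at the endpoint, by oddness and symmetry. So again $|\mathsf R_4|\lesssim k_*^{2s}|k_3|$.
- Otherwise $|\sum\varpi_j|=|2\varpi_1+O(k_3)|\gtrsim\min(k_*,1)$. Put $m'=-\mathsf R_4/\sum\varpi_j$ on this set, and $m'=0$ off it.

Then $m'=O(k_*^{2s})$ and $\mathsf R_4+m'\sum\varpi_j=O(k_*^{2s}|k_3|)$. By (3.1), the latter contributes $O(\epsilon^{2s+8})$. The nonlinear terms in $\frac d{dt}[m']$ are $O(\epsilon^{2s+7}\cdot\epsilon^2)$. The terms from the $O(r^4)$ part of $f$ are $O(\epsilon^{2s+3}\cdot\epsilon^6)$.

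**Conclusion.** The energy $\mathcal E=\epsilon^{-2s-3}\operatorname{Re}\big(\sum[m_n]+[m']\big)$ therefore satisfies
$$|\dot{\mathcal E}|\le C(\mathcal N)\epsilon^5 .$$
The conserved Hamiltonian $\int e$, with $e=\frac12p^2+\int_0^rf$, gives $\|z\|_{0,\epsilon}\le C\epsilon^2$ as long as $\epsilon^2\mathcal N$ is small. Interpolating with this bound in the proof of (3.1) gives
$$|\mathcal E-\epsilon^{-2s-3}[m_2]|\le C(1+\mathcal N)^{2-1/s}+C(\mathcal N)\epsilon^2 .$$
So $C^{-1}\mathcal N^2-C\le\mathcal E\le C\mathcal N^2+C$ as long as $C(\mathcal N)\epsilon^2\le1$. A continuity argument completes the proof. ∎

From now on, fix a final time $t_1\le c\epsilon^{-5}$, consider $0\le t\le t_1$, and put
$$\delta=\epsilon^2,\qquad T_1=\epsilon^3t_1,\qquad\ell=1+T_1,\qquad\mu=\delta\ell\le1 .$$

**Lemma 4.** $\|(1+\epsilon(x-t)_+/\ell)^4(r,p)\|_2\le C\epsilon^{3/2}$.

*Proof.* Choose $h_0(y)\simeq(1+y_+)^4$ with $(\log h_0)'=\chi_0^2$, where $\chi_0$ and all its derivatives are bounded. Put $h=e^\phi=h_0(\epsilon(x-t)/\ell)$. Let $\lambda$ be the odd convolution kernel of $\Lambda$. Then
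$$\tfrac d{dt}\int h^2e=-2\int\phi'h^2e+\iint\lambda(x-y)\big(h^2(x)-h^2(y)\big)\,p(x)\,f(r(y)).$$
Taylor expansion about the midpoint gives
$$h^2(x)-h^2(y)=h(x)h(y)\Big(2(x-y)\sqrt{\phi'(x)\phi'(y)}+O\big((\epsilon/\ell)^3|x-y|^3e^{C\epsilon|x-y|}\big)\Big).$$
Convolution with $x\lambda(x)$ has norm $\sup|\omega'|=1$, and $\int|x|^3e^{|x|/2}|\lambda|<\infty$. So the double integral is at most
$$\int\phi'h^2(p^2+f(r)^2)+C(\epsilon/\ell)^3\int h^2e.$$
Since $p^2+f(r)^2\le2(1+C\epsilon^2)e$ and $0\le\phi'\le C\epsilon/\ell$, we obtain $\frac d{dt}\int h^2e\le C\epsilon^3\ell^{-1}\int h^2e$. As $\epsilon^3t_1\le\ell$, Gronwall's inequality gives the claim. ∎

## 4. The normal form

Put $X=\epsilon x$, $\tau=\epsilon t$, $T=\delta\tau$ and $Z=X-\tau$. Call a function $g(X,\tau)$ *controlled* if
$$\|(1+Z_+/\ell)^2\partial_X^jg\|_{L^2_X}\le C$$
for all $j$ up to an order that can be made arbitrarily large by increasing $s$ and $N$. Integration by parts gives
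$$\|(1+Z_+/\ell)^2\partial^jg\|_2^2\lesssim\|(1+Z_+/\ell)^4g\|_2\,\|g\|_{H^{2j}}.\tag{4.1}$$

In (B) let $\Pi$ be the identity. In (F) let $\Pi g(x)=\sum_yg(y)\phi_0(x-y)$, where $\phi_0$ is even and Schwartz, and $2\pi\hat\phi_0$ equals $1$ for $|k|\le1$ and $0$ for $|k|\ge2$. Define $u,v$ by
$$(\Pi r,\Pi p)=\epsilon^2(u+v,\;v-u)(X,\tau).$$
They are controlled, by Proposition 3, Lemma 4 and (4.1).

In (F), $\Pi$ commutes with $\Lambda$. By Poisson summation, $\Pi$ and restriction to the lattice are mutually inverse up to errors coming from frequencies $|k|\ge1$. These errors are $O(\epsilon^{s-j})$ as maps from $\|\cdot\|_{s,\epsilon}$ to $\|\cdot\|_{j,\epsilon}$. Hence $\epsilon^{-2}(\Pi f(r)-f(\Pi r))$ is $O(\epsilon^{s-j})$ in $H^j_X$. It is also bounded in the weighted norm of Lemma 4, so by (4.1) it is $\delta^3$ times a controlled function.

We now expand $\Lambda$ and $f$. The Taylor remainders of $\omega(k)/k$, divided by the corresponding powers of $k$, have rapidly decaying convolution kernels, so they preserve controlled functions. In both models,
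$$u_\tau+u_X=-\delta\,\partial_X(A_1+\delta A_2+\delta^2A_3),\qquad v_\tau-v_X=\delta\,\partial_X(B_1+\delta B_2+\delta^2B_3).\tag{4.2}$$
Here $A_3,B_3$ are controlled and, with $\rho=u+v$,
$$A_1=\gamma u''+\tfrac12\rho^2,\qquad A_2=\gamma'u''''+\tfrac\gamma2(\rho^2)''+\tfrac\beta2\rho^3 .$$
The terms $B_1,B_2$ are obtained by exchanging $u$ and $v$.

Write $\Theta_g=-Jg$, so that $\Theta_g'=g$. We claim
$$|\Theta_u|+|\Theta_v|\le C\min\big(\ell,(\ell+Z_-)^{1/2}\big),\qquad|\Theta_v|\le C(1+Z_-/\ell).\tag{4.3}$$
The square root bound is Cauchy–Schwarz. The bound $C\ell$ follows by integrating the primitives of (4.2) along characteristics, since $\delta\tau\le\ell$. Along the characteristic of $v$ we get more:
$$|\Theta_v|\le C+C\delta\int_0^\infty\big(1+(Z+2\sigma)_+/\ell\big)^{-2}d\sigma\le C+C\delta(\ell+Z_-).$$
Since $\delta\le1/\ell$, this proves (4.3). Also $|\Theta_{v^2}|\le C$ and $|(\partial_\tau-\partial_X)\Theta_{v^2}|\le C\delta$.

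The next lemma is Kodama's transformation [Ko] combined with a decoupling of the two waves; compare [B, GPR]. We write its first order nonlocal part as a change of coordinate, so that no power of $\Theta_u$ enters the remainder.

**Lemma 5.** There are a constant $a_1$, a coordinate $Y=Z+\delta(a_1\Theta_u-\frac12\Theta_v)$, and a function $Q(Y,T)$, Schwartz in $Y$, such that $\|Q(Y,T)-u\|_{H^j_X}\le C\delta$ and
$$Q_T=K_3(Q)+\delta K_5(Q)+\delta^2P,\qquad\|P\|_2\le C\ell,\qquad\|\varrho P\|_2\le C,\tag{4.4}$$
where $\varrho=(1+Y_+/\ell)^2(1+Y_-/\ell)^{-1}$. Moreover $\|\langle Y\rangle^j(Q(\cdot,0)-U_0)\|_{H^j}\le C\delta$. Here $j$ may be prescribed, if $s$ and $N$ are large enough.

*Proof.* Let $\mathcal D=\partial_\tau+\partial_X$. Then
$$Y_X=1+\delta(a_1u-\tfrac12v),\qquad\mathcal DY=-\delta v-\delta^2(a_1A_1+\tfrac12B_1)+O(\delta^3).$$
So $X\mapsto Y$ is a diffeomorphism. We have $\partial_Y=Y_X^{-1}\partial_X$, and the derivative at fixed $Y$ is $\delta\partial_T=\mathcal D-(\mathcal DY)\partial_Y$. First take
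$$\tilde Q=u+\delta\big(\tfrac12uv+\tfrac14v^2+a_2u^2+a_3u''\big).$$
Since $\mathcal Dv=2v'+O(\delta)$, the coefficient of $\delta$ in $\delta\tilde Q_T$ is
$$-\gamma u'''-\rho\rho'+uv'+vv'+vu'=K_3(u).$$

The coefficient of $\delta^2$ in $\delta(\tilde Q_T-K_3(\tilde Q))$, with $K_3$ taken in the variable $Y$, is a differential polynomial in $u,v$. It has weight $7$, where $u,v$ have weight $2$ and $\partial$ has weight $1$. Its terms without $v$ are the following.

| Source | Contribution |
|---|---|
| $-\partial_XA_2$ | $-\gamma'u^{(5)}-\gamma(uu'''+3u'u'')-\frac32\beta u^2u'$ |
| $\mathcal D(\frac12uv)$ | $\frac12u^2u'$ |
| $-(\mathcal DY)\partial_Y$ | $a_1\gamma u'u''+(\frac{a_1}2+\frac14)u^2u'$ |
| $\partial_Y-\partial_X$ in $-K_3$ | $-a_1\gamma(3uu'''+4u'u'')-a_1u^2u'$ |
| $a_2u^2+a_3u''$ | $a_2(6\gamma u'u''+u^2u')-2a_3u'u''$ |

Their sum equals $K_5(u)$ if
$$\gamma(1+3a_1)=\tfrac{5\gamma'}{3\gamma},\qquad a_2-\tfrac{a_1}2+\tfrac34-\tfrac32\beta=-\tfrac{5\gamma'}{6\gamma^2},\qquad6\gamma a_2-2a_3-3\gamma(1+a_1)=-\tfrac{10\gamma'}{3\gamma}.$$
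This triangular system determines $a_1,a_2,a_3$. For the equation of [WW] they are $\frac12,-\frac74,-\frac52$.

Each remaining monomial has the form $\mathsf A(u)\mathsf B(v)$ with $\mathsf B$ nonconstant.

- If $\mathsf A$ is constant, then $\mathsf B$ is one of $v^{(5)},vv''',v'v'',v^2v'$. All of these are total derivatives.
- Otherwise $\mathsf B$ is one of $v,v^2,v',v'',v''',vv'$.

So $\mathsf B$ has a primitive $\tilde{\mathsf B}$ that is a differential polynomial, or $\Theta_v$, or $\Theta_{v^2}$. The last two occur only with nonconstant $\mathsf A$. Since $\mathcal D\mathsf A=O(\delta)$ and $\mathcal D\tilde{\mathsf B}=2\mathsf B+O(\delta)$, all these monomials are removed by setting
$$Q=\tilde Q-\tfrac12\delta^2\sum\mathsf A\tilde{\mathsf B}.$$

Each term of the resulting $P$ is a product of a controlled function, bounded functions, and at most one factor $\Theta_v$. Indeed, any further factor $\Theta_v$ comes with a factor $\delta$, and $\delta\Theta_v$ is bounded. The bounds on $P$ and on $Q-u$ now follow from (4.3), because $|Y-Z|\le C\mu\le C$. At $T=0$ all the primitives are bounded and $Y=X+O(\delta)$, which gives the last assertion. ∎

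Define $U^\epsilon$ to be the KdV solution with data $Q(\cdot,0)$. It does not depend on $t_1$. The symmetry $(r,p)(x)\mapsto(r,-p)(-x)$ exchanges the two waves and defines $V^\epsilon$. It therefore suffices to estimate $u$.

## 5. Proof of Theorem 1(a) and (b)

Let $S(T)$ be the flow of $U_T=K_3(U)$. The substitution $q=-U/(6\gamma)$, $t=\gamma T$ brings it to the form used in Theorem 2.

**The linearized flow.** Let $\phi$ be Schwartz and bounded in $H^1$, let $0\le T\le T_1$ and $R\ge1$, and put $I=(-R\ell,\infty)$. Then
$$\|J\,DS(T)(\phi)w\|_{L^2(I)}\le CR^2\ell\,\|\varrho w\|_2,\qquad\|J\,DS(T)(\phi)w\|_{L^1(I)}\le CR\ell\,\|\langle Y\rangle w\|_1.\tag{5.1}$$
To prove this, split $w=\sum_{i\ge0}w_i$, with $w_0$ supported in $Y\le R\ell$ and $w_i$ in $2^{i-1}R\ell<Y\le2^iR\ell$. Apply Schur's test and (1.4) with $\alpha_i=(2^iR\ell)^{-1}$. In both $L^1$ and $L^2$, the norm of $\mathcal Kw_i$ on $I$ is at most $C2^iR\ell\,\|e^{\alpha_iY}w_i\|$. Summing over $i$ gives (5.1).

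**The error identity.** Put $W(T)=S(T_1-T)Q(T)$. Then $W(0)=U^\epsilon(T_1)$ and $W(T_1)=Q(T_1)$, and $W$ is bounded in any prescribed $H^j$. Since $K_5$ is a symmetry, $DS(T)(\phi)K_5(\phi)=K_5(S(T)\phi)$. So (4.4) gives
$$W(T)-W(0)=\delta\int_0^TK_5(W)\,dT'+\mathcal R(T),\qquad\mathcal R(T)=\delta^2\int_0^TDS(T_1-T')(Q)\,P\,dT'.\tag{5.2}$$
By (5.1), applied also along the segment from $U_0$ to $Q(\cdot,0)$,
$$\|J\mathcal R\|_{L^2(I)}\le CR^2\mu^2,\qquad\|J(U^\epsilon-U)(T_1)\|_{L^1\cap L^2(I)}\le CR^2\mu.\tag{5.3}$$

**The left tail.** For any prescribed $m$,
$$\|W(T)\|_{L^2(\mathbb R\setminus I)}+\|U(T_1)\|_{L^2(\mathbb R\setminus I)}\le C(R^{-m}+\mu^2).\tag{5.4}$$
Indeed, each of these functions is the endpoint of a trajectory $g$ on $[0,T_1]$ that follows (4.4) for some time and KdV afterwards. Let $\chi$ be a smooth cutoff at scale $R\ell$, equal to $1$ for $Y\le-R\ell$ and to $0$ for $Y\ge-R\ell/2$. Put $y=\|\chi^ng\|_2^2$, with $n$ large.

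Both $gK_3(g)$ and $gK_5(g)$ are derivatives of differential polynomials that are at least quadratic. Hence
$$y'\le\frac C{R\ell}\sum_{j\le4}\|\chi^{n-1}\partial^jg\|_2^2+C\delta^2\ell\sqrt y\le\frac C{R\ell}\|\chi^{n-5}g\|_{H^4}^2+C\delta^2\ell\sqrt y .$$
Hölder's inequality and interpolation with the $H^n$ bound give $\|\chi^{n-5}g\|_{H^4}^2\le Cy^{1-9/n}$. Integrating in time and using Young's inequality, we get
$$\sup y\le C\big(y(0)+R^{-n/9}+\mu^4\big).$$
The decay of the data gives $y(0)\le CR^{-2m}$, and (5.4) follows.

**Interpolation.** Write $g\prec b$ if, for any prescribed $j$ and $\theta<1$, we have $\|g\|_{H^j}\le Cb^\theta$ once $s$ and $N$ are large enough. All functions here are bounded in high Sobolev norms, including $\mathcal R$ by the first identity in (5.2). So it suffices to check $j=0$.

Take $R=\mu^{-2/m}$ with $m$ large. On $I$, interpolate (5.3) with the high Sobolev bounds. On $\mathbb R\setminus I$, use (5.4), interpolated in the same way to handle $K_5(W)$. This gives
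$$\mathcal R\prec\mu^2,\qquad(U^\epsilon-U)(T_1)\prec\mu.\tag{5.5}$$
Then (5.2) gives $\|W(T)-W(0)\|_{H^j}\le C\mu$. Inserting this back into (5.2),
$$Q(T_1)-\big(U^\epsilon+\delta T_1K_5(U^\epsilon)\big)(T_1)\prec\mu^2.\tag{5.6}$$

**Return to the original variables.** On $Z\ge-R\ell-C$, (4.3) gives $|Y-Z|\le C\delta\sqrt{R\ell}=C\epsilon\mu^{1/2-1/m}$. On the complement, both $Q(Y)$ and $Q(Z)$ are $O(\mu^2)$ in $L^2$, by (5.4). Since $\delta\le\epsilon\mu^{1/2}\le\mu$, Lemma 5 and (5.6) yield
$$u-\big(U^\epsilon+\delta T_1K_5(U^\epsilon)\big)(Z,T_1)\prec\mu^2+\epsilon\mu^{1/2}.$$
In (F) we return to the lattice using the properties of $\Pi$ and the inequality
$$\Big|\epsilon\sum_xg(\epsilon x)^2-\|g\|_2^2\Big|\le2\epsilon\|g\|_2\|g'\|_2.\tag{5.7}$$
Since $\delta T_1=\epsilon^5t_1$, this proves (b). Part (a) follows from (b) and (5.5). ∎

## 6. Proof of Theorem 1(c)

By symmetry assume that $U_0$ is not reflectionless. Let $\epsilon^5t_\epsilon\to\mu_0>0$, so that $T=\epsilon^3t_\epsilon\to\infty$. Part (b) with $\theta=\frac34$, together with (5.5) and (5.7), gives
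$$\operatorname{err}[U,V](t_\epsilon)\ge\big\|(U^\epsilon-U+\mu_0K_5(U))(T)\big\|_2-C\mu_0^{3/2}-o(1).\tag{6.1}$$

We test against the radiation in $U$. Use the variables $q=-U/(6\gamma)$ and $t=\gamma T$, and let $\mathsf r(k)$ be the reflection coefficient of $q(0)$. Put $k_0=\sqrt{-x/(12t)}$ and $\nu=-\frac1{2\pi}\log(1-|\mathsf r(k_0)|^2)$. The asymptotics in the similarity region [GT] state that, uniformly for $k_0$ in compact subsets of $(0,\infty)$,
$$q=\Big(\frac{4\nu k_0}{3t}\Big)^{1/2}\sin\Phi+o(t^{-1/2}),\qquad\Phi=16tk_0^3-\nu\log(192tk_0^3)+\Phi_0(k_0).$$
For Schwartz data, the explicit function $\Phi_0$ is smooth where $\mathsf r\ne0$.

Choose a nonzero $\chi\ge0$ in $C_c^\infty(0,\infty)$, supported where $\mathsf r\neq0$, and put $\varphi=t^{-1/2}\chi(k_0)\cos\Phi$. Then $\|\varphi\|_2\le C$, $\|\varphi\|_{W^{1,\infty}}\le Ct^{-1/2}$, and $\varphi$ is supported in $|x|\le Ct$. By the $L^1$ bound in (5.3),
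$$\langle U^\epsilon-U,\varphi\rangle=\langle J(U^\epsilon-U),\varphi'\rangle\to0 .$$
The nonlinear terms of $K_5(U)$ are bounded in $L^1$, so their pairing with $\varphi$ also tends to zero.

For the linear term, $\Phi_x=-2k_0+o(1)$ and the higher $x$-derivatives of $\Phi$ are $o(1)$. So $\varphi^{(5)}=t^{-1/2}\big(\chi(k_0)(2k_0)^5\sin\Phi+o(1)\big)$, and
$$\langle q,\varphi^{(5)}\rangle\to12\int\chi(k)\,(2k)^5\Big(\frac{4\nu(k)k}3\Big)^{1/2}k\,dk>0 .$$
Thus the norm in (6.1) is at least $2c_1\mu_0-o(1)$, with $c_1>0$ independent of $\mu_0$. Choosing $\mu_1$ small, with $C\mu_1^{1/2}\le c_1$, proves (c). ∎

## 7. Periodic data

**Theorem 6.** Let $U_0,V_0$ be smooth, $1$-periodic and of mean zero. In case (F) let $1/\epsilon$, the number of particles, be an integer. With norms taken over one period,
$$\operatorname{err}[U,V](t)\le C(\epsilon^2+\epsilon^5t)\qquad\text{for }0\le t\le c\epsilon^{-5}.$$

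*Proof.* The symbol identities in Proposition 3 are pointwise. Its proof therefore applies unchanged, with $dk$ replaced by $2\pi\epsilon$ times counting measure on $2\pi\epsilon\mathbb Z$.

In §4, drop the weights. The means of $u$ and $v$ are conserved and are $O(\delta^3)$, so we subtract them and absorb the error in $A_3,B_3$. Let $\Theta_g$ be the mean zero primitive of $g-\int_0^1g$. All primitives are now bounded. The subtracted means of $v^2$, $A_1$ and $B_1$ produce only one new term at order $\delta$ in Lemma 5:
$$Q_T=K_3(Q)+\delta K_5(Q)+\delta\,b(T)Q_Y+\delta^2P,\qquad|b|+\|P\|_{H^1}\le C,\qquad|Y-Z|\le C\delta .$$

In place of Theorem 2 we use Birkhoff coordinates [KaP]. These give a real analytic diffeomorphism from the mean zero space $H^j_0(\mathbb T)$ onto the sequence space $h^{j+1/2}$, for every $j\ge0$. In them the flow is $z_n\mapsto e^{i\omega_nT}z_n$, and $\big((\omega_n-\omega_n(0))/n\big)_n$ is a real analytic $\ell^\infty$-valued function on $H^1_0$.

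Differentiate this formula, and use that bounded subsets of $H^2$ are precompact in $H^1$. For $\phi$ bounded in $H^2$ we obtain
$$\|DS(T)(\phi)w\|_2\le C(1+T)\|w\|_{H^1}.$$
Nonzero means are covered by the Galilean identity $S(T)(\phi+m)=m+(S(T)\phi)(\cdot-mT)$.

Since $Q_Y$ is also a symmetry, the argument for (5.2) gives $\|Q(T_1)-U(T_1)\|_2\le C(\delta\ell+\delta^2\ell^2)\le C\mu$. We return to $u$ as before. On the lattice, (5.7) gives $\epsilon\sum g(\epsilon x)^2\le C(\|g\|_2^2+\epsilon^4\|g''\|_2^2)$, which completes the proof. ∎
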